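\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Zp}{\mathbb{Z}_{+}}
\newcommand{\Zn}{\mathbb{Z}_{\ge0}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\tg}{\tilde g}
\newcommand{\tn}{\tilde\nabla}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\tr}{tr}
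\DeclareMathOperator{\contr}{contr}

\begin{document}
\title{Conformally invariant operators on densities:\\ completeness at all weights and all orders.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all natural conformally invariant multilinear differential operators on densities, in every dimension $n\ge3$, for all weights and with no bound on the order. Every such operator is induced by complete contractions on the ambient space, unless all input weights are non-negative integers and the output weight is an integer $\le -n$. In that case we compute the quotient exactly and give explicit representatives. In particular, the ambient construction is complete for a single density of weight $w$ if and only if $w$ is not a positive integer. The proof identifies the quotient with a cohomology group of the complex null cone.
\end{abstract}

\section{Introduction}

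This paper answers the completeness question for conformally invariant differential operators on densities. The standard source of such operators is the ambient metric of Fefferman and Graham \cite{FG}. One extends the densities to the ambient space and takes complete contractions of their derivatives and of the derivatives of the ambient curvature. The operators obtained in this way are called Weyl operators, and the question is whether there are any others.

Alexakis \cite{A} proved that there are none when the total number $K$ of derivatives is at most $n$, subject to further restrictions in even dimensions and at the weights where harmonic extension is obstructed. We treat all $K$, all weights and both parities of $n$. The answer is not always the expected one. For each positive integer $w$ there are invariant operators on densities of weight $w$ which do not depend on an orientation and are not Weyl operators. We construct a space of such operators from the tractor curvature, and we prove that it is a complement to the Weyl operators (Theorem \ref{main}).

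Our method is to let the base point vary. An invariant operator defines a regular function of a non-zero null vector $e$ and of jets at $e$. It is a Weyl operator exactly when this function extends polynomially to $e=0$. The obstruction to extending lies in a cohomology group of the punctured null cone, which we compute.

\medskip
{\it Outline of the paper:} Sections 2 and 3 fix the problem and the notation. Section 4 describes the Weyl operators and constructs the exceptional ones. The results are stated in section 5. Section 6 divides the proof into three propositions and proves the first; the other two are proved in section 7. Section 8 shows that in odd dimensions our Weyl operators are those of \cite{A}. Two computations are left to the appendix.

\medskip
{\it History of the problem and earlier results:} Eastwood and Graham \cite{EG} solved the problem on the sphere when $w$ is not a non-negative integer and harmonic extension is unobstructed. Bailey, Eastwood and Graham \cite{BEGr} treated scalar invariants of curvature, in odd dimensions and below the obstruction in even dimensions. They also treated a part of the jets of a density of weight $w\in\Zn$, and they discovered exceptional invariants, all of which depend on an orientation. These were constructed by Bailey and Gover \cite{BG}. Gover \cite{Go} developed an approach through tractor calculus. Graham and Hirachi \cite{GH} described the scalar curvature invariants in even dimensions, using inhomogeneous ambient metrics and combinations independent of their ambiguity. For densities coupled to curvature, the strongest completeness results we know are those of \cite{A}. More recent work, such as \cite{CLY,CC} and the survey \cite{C}, constructs families of multilinear operators from tangential ambient operators.

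We borrow several ideas. The use of Euler's relation to express lower derivatives through higher ones comes from \cite{EG}. The removal of null vectors by the operator $D$ comes from \cite{BEGr}. Our exceptional operators follow the pattern of \cite{BG}. Our resolution of the linearized curvature is a relative of the ambient deformation complex in \cite{Gr}.

\medskip
{\it Applications:} The formally self-adjoint polydifferential operators of homogeneity $-2k>-n$ studied in \cite{C} act on densities of negative weight. By Theorem \ref{main}, all of them are Weyl operators. We also complete the description of the M\"obius invariant operators on the sphere (Theorem \ref{flat}).

\section{Formulation of the problem.}

Fix $n\ge3$ and $\kappa\ge0$. We consider operators on Riemannian $n$-manifolds which are linear in each of $\kappa$ functions.

\begin{definition}
A {\it natural operator of weight $-K$} is a fixed linear combination $L_g(f_1,\dots,f_\kappa)$ of complete contractions
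\[
\contr(\nabla^{(m_1)}R\otimes\dots\otimes\nabla^{(m_s)}R\otimes\nabla^{(p_1)}f_1\otimes\dots\otimes\nabla^{(p_\kappa)}f_\kappa)
\]
with $\sum(m_j+2)+\sum p_i=K$. Given real numbers $w_1,\dots,w_\kappa$, put $b=\sum w_i-K$. We call $L$ {\it conformally invariant} if, for all $\phi$,
\[
L_{e^{2\phi}g}(e^{w_1\phi}f_1,\dots,e^{w_\kappa\phi}f_\kappa)=e^{b\phi}L_g(f_1,\dots,f_\kappa).
\]
The space of these operators is denoted by $\mathcal I(\mathbf w;b)$.
\end{definition}

Such an $L$ is a map of density bundles $\cE[w_1]\times\dots\times\cE[w_\kappa]\to\cE[b]$. As in \cite{A}, no orientation is used, and $K$ is even. An operator of homogeneity $\kappa$ in one density $f$ is identified with its polarization, which is a symmetric element of $\mathcal I(w,\dots,w;b)$. The problem is to describe $\mathcal I(\mathbf w;b)$.

\section{Notation.}

$\Zp$ is the set of strictly positive integers. $W$ is $\mathbb R^{n+2}$ with a form $\eta$ of signature $(n+1,1)$, or its complexification. We identify $W$ with $W^*$, and put $Q(y)=\eta(y,y)$ and $G=O(n+2,\mathbb C)$. Operators are allowed complex coefficients; the real statements follow by taking real parts.

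$\cP_w$ is the space of homogeneous polynomials of degree $w$ on $W$. The harmonic ones form $\cH_w\cong\cP_w/Q\cP_{w-2}$, which we also view as the space of trace-free symmetric $w$-tensors. Contraction of the last index of a tensor with a vector is written as juxtaposition, so $(Ry)_{IJK}=R_{IJKL}y^L$. The linearized curvature of a symmetric tensor field $h$ on $W$ is
\[
\Riem(h)_{IJKL}=\tfrac12(\partial_J\partial_Kh_{IL}+\partial_I\partial_Lh_{JK}-\partial_I\partial_Kh_{JL}-\partial_J\partial_Lh_{IK}).
\]
Let $\Theta=y^I\partial_I$. If $\Theta h=0$ and $\alpha=hy$, the product rule gives
\begin{equation}\label{Ry}
\Riem(h)_{IJKL}\,y^L=-\tfrac12\,\partial_K(\partial_I\alpha_J-\partial_J\alpha_I).
\end{equation}

\section{The construction of the operators.}

\subsection{Pre-ambient metrics and Weyl operators.}

Let $\cG$ be the metric bundle of $(M,[g])$ and $T$ the generator of its dilations. A density of weight $w$ is a function on $\cG$ homogeneous of degree $w$. By a {\it pre-ambient metric} we mean a Lorentzian metric $\tg$ on a dilation invariant neighbourhood of $\cG$ in $\cG\times\mathbb R$ with three properties: it is homogeneous of degree two, it pulls back to the tautological tensor on $\cG$, and $\tn T=\mathrm{Id}$. These are the straight pre-ambient metrics of \cite[Ch.~2]{FG}. We impose no condition on the Ricci curvature. The Fefferman--Graham ambient metric can be chosen to be one of them.

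Given homogeneous extensions $u_i$ of the densities $f_i$, we form the contractions
\begin{equation}\label{amb}
\contr(\tn^{(m_1)}\tilde R\otimes\dots\otimes\tn^{(m_s)}\tilde R\otimes\tn^{(p_1)}u_1\otimes\dots\otimes\tn^{(p_\kappa)}u_\kappa).
\end{equation}

\begin{definition}\label{weyl}
$L\in\mathcal I(\mathbf w;b)$ is a {\it Weyl operator} if some fixed linear combination of contractions (\ref{amb}) restricts on $\cG$ to $L(f_1,\dots,f_\kappa)$, for {\it every} pre-ambient metric and {\it all} homogeneous extensions $u_i$. These operators form a subspace $\mathcal W(\mathbf w;b)$.
\end{definition}

In particular the formula holds for the Fefferman--Graham metric, and it does not depend on the ambiguity of that metric when $n$ is even. It also holds for the harmonic extensions when they exist.

\subsection{The exceptional operators.}

We use the tractor calculus of \cite{BEGo}. Let $\nabla$ be the tractor connection and $\Omega$ its curvature, a $2$-form with values in the tractor bundle modelled on $\Lambda^2W$. Let $D$ be Thomas's conformally invariant operator, which lowers the weight by one and adds a tractor index. On the sphere, tractors of weight $\omega$ are tensor-valued functions of degree $\omega$ on the null cone of $W$, the connection is $d$, and
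\begin{equation}\label{D}
D_I=(n+2\omega-2)\,\partial_I-y_I\Delta .
\end{equation}
For $f\in\cE[w]$ with $w\in\Zn$, let $Uf$ be the trace-free symmetric part of $D_{I_1}\cdots D_{I_w}f$. This is a tractor of weight zero modelled on $\cH_w$.

Suppose now that
\begin{equation}\label{res}
w_1,\dots,w_\kappa\in\Zn\qquad\text{and}\qquad d:=-n-b\in\Zn .
\end{equation}
For $s\ge0$ and $S\subset\{1,\dots,\kappa\}$ with $2s+|S|=n$, put
\[
\fB_S=\Hom_G\bigl(\Sym^s(\Lambda^2W)\otimes\cH_{w_1}\otimes\dots\otimes\cH_{w_\kappa},\ \cH_d\otimes\det\bigr).
\]
Let $\fB_s=\bigoplus_{|S|=n-2s}\fB_S$ and $\fB=\bigoplus_s\fB_s$.

Given $\Phi\in\fB_S$, set $\theta_i=\nabla Uf_i$ for $i\in S$ and $\theta_i=Uf_i$ otherwise. Wedging the form indices, we obtain a tractor-valued $n$-form $\Phi(\Omega,\dots,\Omega,\theta_1,\dots,\theta_\kappa)$. Its Hodge dual is a tractor of weight $-n$. The factor $\det$ and the Hodge star each require an orientation, and the two choices cancel.

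\begin{definition}
The {\it exceptional operator} attached to $\Phi\in\fB_S$ is
\[
L_\Phi(f_1,\dots,f_\kappa)=D^{I_1}\cdots D^{I_d}\,\bigl(*\,\Phi(\Omega,\dots,\Omega,\theta_1,\dots,\theta_\kappa)\bigr)_{I_1\dots I_d}.
\]
We extend $\Phi\mapsto L_\Phi$ linearly to $\fB$.
\end{definition}

Each step is natural and conformally invariant, so $L_\Phi\in\mathcal I(\mathbf w;b)$.

\subsection{Examples.}\label{ex}

(a) Let all weights equal $w\in\Zp$, and take $\kappa=n+1$, $S=\{1,\dots,n\}$. Let $\Phi(p_1,\dots,p_{n+1})$ be the Jacobian determinant of $(Q,p_1,\dots,p_{n+1})$, taken modulo $Q$. Here $d=1+(n+1)(w-1)$. Write $Q=2y^0y^\infty+\sum(y^i)^2$. On the harmonic polynomials $(y^0)^{w-1}y^1,\dots,(y^0)^{w-1}y^n,(y^0)^w$, the value of $\Phi$ is $\pm2w(y^0)^d$. Hence $\Phi\neq0$, and we obtain an operator $\cE[w]\to\cE[-(n+1)w]$ of homogeneity $n+1$.

(b) Let all weights equal $1$. For $0\le 2s\le n$ take $\kappa=n-2s+1$, $S=\{1,\dots,\kappa-1\}$ and $d=1$. Put
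\[
\Phi(a,\dots,a,v_1,\dots,v_\kappa)=\star(a^{\wedge s}\wedge v_1\wedge\dots\wedge v_\kappa),
\]
where $\star$ is the Hodge star of $W$. This is non-zero, and $K=2n+2-2s$. For $n$ even and $s=n/2$ we obtain a {\it linear} operator $\cE[1]\to\cE[-n-1]$ with $K=n+2$. For $n$ odd and $s=(n-1)/2$ we obtain a quadratic operator with $K=n+3$.

\section{The completeness theorems.}

\begin{theorem}\label{main}
Let $n\ge3$ and $\kappa\ge0$, and let $w_1,\dots,w_\kappa,b$ be real.
\begin{enumerate}
\item If (\ref{res}) fails, then $\mathcal I(\mathbf w;b)=\mathcal W(\mathbf w;b)$.
\item If (\ref{res}) holds, then $\Phi\mapsto L_\Phi$ is injective on $\fB$, and
\[
\mathcal I(\mathbf w;b)=\mathcal W(\mathbf w;b)\oplus\{L_\Phi:\Phi\in\fB\}.
\]
\end{enumerate}
\end{theorem}

When the ambient metric and the harmonic extensions are unobstructed, the independence of choices in Definition \ref{weyl} costs nothing.

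\begin{theorem}\label{odd}
Let $n$ be odd and $w_i+\frac n2\notin\Zp$ for all $i$. Then $\mathcal W(\mathbf w;b)$ is the span of all contractions (\ref{amb}) of weight $-K$ formed from the Ricci-flat ambient metric and the harmonic extensions. That is, it is the space of Weyl operators of \cite{A}.
\end{theorem}

\begin{theorem}\label{flat}
Theorem \ref{main} also holds for M\"obius invariant multilinear differential operators on $S^n$, with the flat ambient metric and with $\fB_0$ in place of $\fB$.
\end{theorem}

Thus, for $n$ and $w_i$ as in Theorem \ref{odd}, every such operator on the sphere has a curved analogue.

\begin{corollary}\label{one}
All natural conformally invariant operators on one density $f\in\cE[w]$ are Weyl operators if and only if $w\notin\Zp$. For $w\in\Zp$, homogeneity $\kappa$ and target $\cE[-n-d]$ with $d\in\Zn$, the quotient by the Weyl operators is
\[
\bigoplus_{2s+j=n}\Hom_G\bigl(\Sym^s(\Lambda^2W)\otimes\Lambda^j\cH_w\otimes\Sym^{\kappa-j}\cH_w,\ \cH_d\otimes\det\bigr).
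\]
\end{corollary}

\begin{corollary}\label{low}
For any weights, every invariant operator with $K\le n+1$ is a Weyl operator. This fails for $K=n+2$ if $n$ is even, and for $K=n+3$ if $n$ is odd.
\end{corollary}

\begin{proof}[Proof of the corollaries]
By Weyl's theorem \cite{W}, an element of $\fB_S$ is a combination of contractions containing one volume form of $W$. Its $n+2$ indices are skew. So each $\Lambda^2W$ absorbs at most two of them, and each symmetric tensor at most one. Hence $\fB_S\ne0$ implies
\[
n+2\le 2s+\#\{i:w_i>0\}+\min(d,1)\le 2s+K-n .
\]
Since $2s\le n$, this forces $K\ge n+2$, and it is impossible if all $w_i=0$.

Permuting the arguments of $L_\Phi$ permutes the slots of $\Phi$ and the set $S$, with the sign produced by reordering the $1$-forms $\theta_i$. Taking symmetric parts in Theorem \ref{main} gives the formula in Corollary \ref{one}. The examples in section \ref{ex} are non-zero elements of that space, and they prove the negative statements.
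\end{proof}

{\it Comparison with \cite{A}:} Theorems \ref{main} and \ref{odd} remove the bound $K\le n$ from Theorem 1 of \cite{A} at unobstructed weights $w\notin\Zp$. Equivalently, they remove both arithmetic conditions on $\kappa w-K$ from Theorem 4 there. They also show that the hypothesis $w\notin\Zp$ of that theorem cannot be dropped, and they say exactly what is missing without it. In even dimensions and at obstructed weights, Theorem \ref{main} needs no bound on $K$ and none of the restrictions on the parameters $\beta,\gamma$ of \cite{A}.

In these obstructed cases two qualifications are in order. First, as in \cite{GH}, it is the whole linear combination that is independent of choices. Under the restrictions of \cite{A}, each contraction is separately well defined. Second, the directness of the sum in Theorem \ref{main} refers to Definition \ref{weyl}. For $n$ even and $\Phi\in\fB_s$ with $s>0$, we do not prove that $L_\Phi$ has no formula valid only for Fefferman--Graham metrics.

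\section{Proof of Theorems \ref{main} and \ref{flat}: the reduction.}

{\it Outline of the ideas:} In normal coordinates, the jets of a pre-ambient metric are cut out by {\it linear} equations, which depend on the null vector $e=T$. So an invariant operator splits into homogeneous pieces, each of which is an invariant of a linear system on flat space. We resolve these systems by flat modules over the coordinate ring of the null cone. Most terms of the resolutions are divisible by $e$ and contribute no cohomology. What remains is one copy of $\Lambda^2W$ in degree two for the curvature, and one copy of $\cP_w$ in each of the degrees zero and one for a density of weight $w\in\Zn$. These correspond to $\Omega$, $Uf$ and $\nabla Uf$. The cone has higher cohomology only in degree $n$, which is why $n$-forms appear.

\subsection{Flat invariants, and the three steps.}

Let $A=\mathbb C[W]/(Q)$, with coordinates denoted by $e$, and let $\fm$ be the ideal they generate. The punctured complex null cone $\cN=\operatorname{Spec}A\setminus\{0\}$ is a single $G$-orbit. Put $y=e+x$. We consider formal power series in $x$, and write $u^l$ for the part of $u$ of degree $l$. The two basic systems are
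\begin{align}
&\Theta u=wu,\label{J}\\
&\Theta R=-2R,\qquad Ry=0.\label{K}
\end{align}
Here and below, $R$ is a series of algebraic curvature tensors with $\partial_{[M}R_{IJ]KL}=0$.

Any such linear system defines an $A$-module, generated by the Taylor coefficients of the unknown subject to the equations. Homomorphisms from it to an $A$-module $Y$ are the solutions with coefficients in $Y$. Hence an $A$-linear formula sending solutions of one system to solutions of another induces a map of modules in the opposite direction.

Let $\cJ_w$ and $\cK$ be the modules of (\ref{J}) and (\ref{K}), and put
\[
\cM_s=\Sym^s_A\cK\otimes_A\cJ_{w_1}\otimes_A\dots\otimes_A\cJ_{w_\kappa}.
\]
We grade these modules by giving $e$, $u^l$ and $R^m$ the degrees $1$, $w-l$ and $-2-m$. We use the same letters for the associated sheaves on $\cN$.

\begin{definition}
Let $V$ be a finite-dimensional $G$-module. A {\it flat invariant} with values in $V$ is a $G$-invariant element $\sI$ of $\Gamma(\cN,\cM_s)\otimes V$. It is {\it polynomial} if it lies in the image of $\cM_s\otimes V$. It is {\it tangential} if it vanishes whenever some $u_i$ is a multiple of $Q(y)$.
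\end{definition}

Since $\cN$ is homogeneous, flat invariants correspond to elements of the fibre at one point $e_0$ which are fixed by the stabilizer of $e_0$. Concretely, these are invariant polynomials on the space of formal solutions at $e_0$, of degree $s$ in $R$ and linear in each $u_i$. For the same reason, exactness on $\cN$ of an equivariant complex can be tested in one fibre. Since $G$ is reductive, a polynomial flat invariant is represented by an invariant polynomial in $e$ and the Taylor coefficients.

\begin{proposition}\label{p1}
To each $L\in\mathcal I(\mathbf w;b)$ there are attached, linearly in $L$, scalar tangential flat invariants $\sI_s(L)\in\Gamma(\cN,\cM_s)$ of degree $b$. The operator $L$ is a Weyl operator if and only if all $\sI_s(L)$ are polynomial.
\end{proposition}

\begin{proposition}\label{p2}
If (\ref{res}) fails, every flat invariant of degree $b$ is polynomial. If (\ref{res}) holds, there is a linear map $\ob$ from the $V$-valued flat invariants of degree $b$ onto
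\[
\bigoplus_{|S|=n-2s}\Hom_G\bigl(\Sym^s(\Lambda^2W)\otimes\cP_{w_1}\otimes\dots\otimes\cP_{w_\kappa},\ \cH_d\otimes\det\otimes V\bigr),
\]
whose kernel consists of the polynomial invariants. If $\sI$ is scalar and tangential, then $\ob\sI\in\fB_s$.
\end{proposition}

\begin{proposition}\label{p3}
Let $\Phi\in\fB_S$ with $|S|=n-2s$. Then $\sI_t(L_\Phi)=0$ for $t<s$, and $\ob\sI_s(L_\Phi)=c_S\Phi$ with $c_S\ne0$ independent of $\Phi$.
\end{proposition}

{\it Proof that the propositions imply Theorems \ref{main} and \ref{flat}:} Part 1 of Theorem \ref{main} follows from Propositions \ref{p1} and \ref{p2}. If (\ref{res}) holds, the map $L\mapsto\sum_s\ob\sI_s(L)$ sends $\mathcal I(\mathbf w;b)$ to $\fB$ and has kernel $\mathcal W(\mathbf w;b)$. By Proposition \ref{p3}, its composition with $\Phi\mapsto L_\Phi$ is triangular with invertible diagonal blocks. This proves part 2.

A M\"obius invariant operator on the sphere defines a tangential flat invariant with $s=0$. So the same argument, with $R=0$ throughout, proves Theorem \ref{flat}. $\Box$

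\subsection{Proof of Proposition \ref{p1}.}

The following lemma is proved in the appendix.

\begin{lemma}\label{normal}
(i) Let $\tg$ be a pre-ambient metric and $p\in\cG$. Identify the tangent space at $p$ isometrically with $W$, and put $e=T(p)$. In normal coordinates $x$ at $p$ we have $T=\Theta$ and $\tg=\eta+h$, with $hx=hy=0$ and $\Theta h=0$. The series $R=\Riem(h)$ solves (\ref{K}), and
\begin{equation}\label{hR}
h_{IK}=-\sum_{l\ge2}\frac{2}{l(l+1)}R^{l-2}_{IJKL}\,x^Jx^L .
\end{equation}
(ii) Every real solution of (\ref{K}) at a real $e\in\cN$ arises in this way from some pre-ambient metric.
\end{lemma}

Take a real $e\in\cN$ and real solutions $R,u_1,\dots,u_\kappa$ at $e$, and define $h$ by (\ref{hR}). Let $\iota:(\mathbb R^n,0)\to(W,e)$ parametrize a cross-section of the real null cone. Put $g=\iota^*(\eta+h)$ and $f_i=\iota^*u_i$, and define
\[
\sI(e,R,u)=L_g(f_1,\dots,f_\kappa)(0).
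\]
Another choice of $\iota$ differs by a diffeomorphism and by a positive factor equal to $1$ at the origin. By homogeneity and $hy=0$, this changes $(g,f_i)$ conformally. So $\sI$ is well defined. It is invariant under $O(n+1,1)$, and it has degree $b$ under dilations.

For fixed $e=e_0$, $\sI$ is a polynomial in finitely many Taylor coefficients, because $h(0)=0$. The real stabilizer of $e_0$ is Zariski dense in the complex one. Hence the part of $\sI$ of degree $s$ in $R$ is a flat invariant, which we call $\sI_s(L)$. It is tangential because $\iota^*Q=0$.

Suppose $L$ is a Weyl operator. In normal coordinates, each contraction (\ref{amb}) is an invariant polynomial in the Taylor coefficients of $h$ and the $u_i$. By Lemma \ref{normal}(ii) and Borel's lemma, all formal data occur. So all $\sI_s(L)$ are polynomial.

Conversely, suppose they are all polynomial. By Weyl's theorem, $\sI$ is then a linear combination of complete contractions of $e$, the $R^m$ and the $u_i^l$. Consider any pre-ambient metric, any extensions $u_i$ and any $p\in\cG$. By Lemma \ref{normal}(i), this combination computes $L$ at $p$.

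Now $u_i^l$ is the symmetrization of $\tn^{(l)}u_i/l!$. The Taylor coefficients of $h$, and hence the $R^m$, are universal combinations of partial contractions of the tensors $\tn^{(j)}\tilde R$; see \cite{E}. So $L$ is a combination of contractions of $T$, $\tn^{(j)}\tilde R$ and $\tn^{(l)}u_i$.

It remains to remove the factors $T$. We have $\tg(T,T)=0$ on $\cG$. Also $\tn T=\mathrm{Id}$, $\tilde RT=0$, and $\tn_T$ acts on a homogeneous tensor as a constant. By the product rule, the contraction of $T$ into any index of $\tn^{(j)}\tilde R$ or $\tn^{(l)}u_i$ is therefore a combination of tensors of the same kind with one derivative fewer. Thus $L$ is a Weyl operator. $\Box$

\section{Proof of Propositions \ref{p2} and \ref{p3}.}

{\it Outline:} We first resolve $\cJ_w$ and $\cK$. We then compute the obstruction by dimension shifting on $\cN$. Finally we identify the obstruction of $L_\Phi$ with a multiple of the $n$-th power of the hyperplane class of a quadric.

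\subsection{Resolutions.}

Call an $A$-module $N$ {\it negligible} if it is the direct limit of a sequence of finite free modules whose transition matrices have entries in $\fm$. Such a module is flat and satisfies $N=\fm N$. By a {\it resolution} of a module we mean an equivariant graded complex $F_\bullet$ of flat modules whose $H_0$ is the given module, and which is exact in positive degrees {\it over $\cN$}.

\begin{lemma}\label{resol}
(i) If $w\notin\Zn$, then $\cJ_w$ is negligible.

(ii) If $w\in\Zn$, then $\cJ_w$ has a resolution
\[
A\otimes\cP_w^*\longrightarrow(A\otimes\cP_w^*)\oplus N,
\]
where $N$ is negligible and contains the image of the differential.

(iii) $\cK$ has a resolution $A\otimes\Lambda^2W\to N_1\to N_0$ with $N_0$ and $N_1$ negligible.

In (ii) and (iii), the spaces $\cP_w^*$ and $\Lambda^2W$ lie in degree zero.
\end{lemma}

\begin{proof}
(i) Equation (\ref{J}) reads $(w-l)u^l=(e\cdot\partial)u^{l+1}$. It expresses each coefficient through the next one, with entries in $\fm$.

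For the remaining parts we test exactness on complex formal solutions at a point $e\in\cN$. Fix a linear form $\lambda$ with $\lambda(e)=1$, so that $\log\lambda(y)$ and $1/\lambda(y)$ are power series in $x$.

(ii) Let $F_0$ be the module of the system
\begin{equation}\label{Jhat}
\Theta u-wu=p(y),\qquad p\in\cP_w,
\end{equation}
in the unknowns $(u,p)$. The differential is the transpose of $(u,p)\mapsto p$, and its cokernel is $\cJ_w$.

In degree $w$, equation (\ref{Jhat}) says $p=(e\cdot\partial)u^{w+1}$. In lower degrees it determines $u^{w-1},\dots,u^0$. In higher degrees it is the recursion of part (i). So the data consist of a free coefficient $u^w$ and the tail $(u^l)_{l>w}$, and the tail generates a negligible module $N$. Note that $F_0/N$ corresponds to the solutions with zero tail, which are the polynomials $u=q(y)$ with $q\in\cP_w$. The map $(u,p)\mapsto p$ is onto at $e$, as $u=p(y)\log\lambda(y)$ shows.

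(iii) Let $N_0$ be the module of the single equation $\Theta R=-2R$. Let $N_1$ be the module of series $C_{IJK}$, skew in $I,J$, with
\[
C_{[IJK]}=0,\qquad\partial_LC_{IJK}=\partial_KC_{IJL},\qquad\Theta C=-C.
\]
Both are negligible, by the argument in (i). The differentials are the transposes of
\begin{equation}\label{cx}
R\longmapsto C=Ry,\qquad C\longmapsto\omega=Cy .
\end{equation}
These maps are well defined. Indeed, for $C=Ry$ the second Bianchi identity gives
\[
\partial_MC_{IJK}-\partial_KC_{IJM}=(\Theta+2)R_{IJKM}=0 .
\]
Also $\partial_L\omega_{IJ}=(\Theta+1)C_{IJL}=0$, so $\omega$ is a constant $2$-form. The composition vanishes, and $H_0=\cK$.

Given a constant $2$-form $\omega$, put $\alpha_J=\frac12y^I\omega_{IJ}\log\lambda(y)$. Then $\Theta\,d\alpha=\omega$, so $C_{IJK}=\partial_K(d\alpha)_{IJ}$ is a preimage of $\omega$.

Now suppose $Cy=0$. By the Poincar\'e lemma, $C_{IJK}=\partial_K\beta_{IJ}$ for a closed $2$-form $\beta$, and $\Theta\beta=Cy=0$. The form $\alpha_J=\frac12y^I\beta_{IJ}$ satisfies $d\alpha=\beta$, $\Theta\alpha=\alpha$ and $\alpha y=0$. Put
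\[
h=(\alpha\otimes\lambda+\lambda\otimes\alpha)/\lambda(y).
\]
Then $\Theta h=0$ and $hy=\alpha$. By (\ref{Ry}), $-2\Riem(h)$ is a preimage of $C$.
\end{proof}

\subsection{Proof of Proposition \ref{p2}.}

Let $Z\subset\mathbb P(W)$ be the $n$-dimensional quadric. Then $H^q(\cN,\cO)=\bigoplus_kH^q(Z,\cO(k))$. We use the following standard facts; see \cite[Ch.~III]{H}.
\begin{itemize}
\item $H^0(\cN,\cO)=A$, and $H^q(\cN,\cO)=0$ for $0<q<n$.
\item $\cN$ is covered by $n+1$ affine open sets, so $H^n$ is right exact on quasi-coherent sheaves.
\item For a flat module $F$ we have $H^q(\cN,F)=F\otimes_AH^q(\cN,\cO)$, by the \v Cech complex.
\item $\Omega^n_Z\cong\cO(-n)\otimes\det$.
\end{itemize}
Put $E=H^n(\cN,\cO)$. By Serre duality, $E$ lives in degrees $\le-n$, and $E_{-n}\cong\det$. Moreover, multiplication by $e^{\otimes d}$ is an isomorphism
\begin{equation}\label{serre}
E_{-n-d}\longrightarrow\cH_d\otimes E_{-n}\cong\cH_d\otimes\det .
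\end{equation}
Every element of $E$ is killed by a power of $\fm$. Hence
\begin{equation}\label{kill}
N\otimes_AE=0\qquad\text{for every negligible }N.
\end{equation}

Take the tensor product of $s$ copies of the resolution of $\cK$ and the resolutions of the $\cJ_{w_i}$. Then pass to coinvariants under permutations of the first $s$ factors. The result $F_\bullet$ is a resolution of $\cM_s$, by the K\"unneth formula in one fibre.

On $\cN$, break $F_\bullet$ into short exact sequences $0\to Y_{p+1}\to F_p\to Y_p\to0$ with $Y_0=\cM_s$. The connecting maps give
\begin{align*}
\Gamma(\cN,\cM_s)/\operatorname{im}\cM_s&\cong H^1(Y_1)\cong\dots\cong H^{n-1}(Y_{n-1})\\
&\cong\ker\bigl(H^n(Y_n)\to H^n(F_{n-1})\bigr)=H_n(F_\bullet\otimes_AE).
\end{align*}
The last equality is the right exactness of $H^n$. Call the composite map $\ob$. It is defined for any resolution, it is $A$-linear and equivariant, and it commutes with chain maps.

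If some $w_i\notin\Zn$, then $F_\bullet\otimes E=0$ by (\ref{kill}). Otherwise, (\ref{kill}) and Lemma \ref{resol} show that $F_\bullet\otimes E$ has zero differential, and that
\[
F_n\otimes_AE=\bigoplus_{|S|=n-2s}\bigl(\Sym^s(\Lambda^2W)\otimes\cP_{w_1}\otimes\dots\otimes\cP_{w_\kappa}\bigr)^*\otimes E .
\]
Here $S$ lists the densities which contribute their term of homological degree one. Each copy of $\Lambda^2W$ has homological degree two, which is why the symmetric power appears. Now tensor with $V$, take the part of degree $b$, and take $G$-invariants, which is an exact operation. With (\ref{serre}), this proves all but the last assertion.

For $w\ge2$, the map $(u,p)\mapsto(Qu,Qp)$ sends solutions of (\ref{Jhat}) of weight $w-2$ to solutions of weight $w$. It therefore gives a chain map between the resolutions. After tensoring with $E$, this map is the transpose of $Q:\cP_{w-2}\to\cP_w$ in both homological degrees. If $\sI$ is tangential, it follows that $\ob\sI$ vanishes on $Q\cP_{w_i-2}$ in each slot. So $\ob\sI\in\fB_s$. $\Box$

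\subsection{Proof of Proposition \ref{p3}.}

{\it Step 1: The lowest order part of $L_\Phi$.} For any $R$ with $\Theta R=-2R$, put $r_{JL}=\eta^{IK}R_{IJKL}$ and $\sigma=\tr r$. Define
\[
k=\frac{Qr-y\otimes ry-ry\otimes y+r(y,y)\eta}{n-2}-\frac{\sigma\,(Q\eta-y\otimes y)}{3(n-1)(n-2)},\qquad R'=R+\Riem(k).
\]
Then $\Theta k=0$ and $ky=0$. So (\ref{Ry}) gives
\begin{equation}\label{Rprime}
R'y=Ry .
\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}\label{curv}
Let $h$ be a smooth symmetric tensor with $\Theta h=0$ and $hy=0$, and let $R=\Riem(h)$. The tractor curvature of the conformal structure induced by $\eta+\varepsilon h$ is $\varepsilon R'+O(\varepsilon^2)$. Here the last two indices of $R'$ are pulled back to the cone.
\end{lemma}

Let $\Lambda^p_e=\{\alpha\in\Lambda^pW:\alpha e=0\}$. An element of $\Lambda^n_e$ induces an $n$-form on $e^\perp/\mathbb Ce$. So wedging and dividing by the volume form defines an equivariant map
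\[
\nu:(\Lambda^2_e)^{\otimes s}\otimes(\Lambda^1_e)^{\otimes|S|}\longrightarrow\det .
\]
Let $U$ now denote the flat operator built from (\ref{D}), with the constants $\omega=w,\dots,1$ fixed. At $x=0$, a solution of (\ref{K}) gives $R'\in\Lambda^2W\otimes\Lambda^2_e$. A solution of (\ref{J}) gives $Uu\in\cH_w$ and $dUu\in\cH_w\otimes\Lambda^1_e$. Define
\[
\hat\Phi=\nu\,\Phi(R',\dots,R',\theta_1,\dots,\theta_\kappa),
\]
where $\theta_i=dUu_i$ for $i\in S$ and $\theta_i=Uu_i$ otherwise. This is a flat invariant of degree $-n$ with values in $\cH_d$.

The operator (\ref{D}) acts on flat invariants by total differentiation in $e$. To see this, note that the relations defining our modules make sense over $\mathbb C[W]$ and are preserved by total derivatives. Also, (\ref{D}) sends multiples of $Q$ to multiples of $Q$. So $D$ acts on $\cM_s$ and on its localizations, and it preserves polynomial invariants.

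Replace $R$ by $\varepsilon R$. The tractor connection, $D$ and the volume form differ from the flat ones by $O(\varepsilon)$. Lemma \ref{curv} therefore gives
\begin{equation}\label{lowest}
\sI_t(L_\Phi)=0\quad(t<s),\qquad\sI_s(L_\Phi)=D^{I_1}\cdots D^{I_d}\hat\Phi_{I_1\dots I_d},
\end{equation}
up to a non-zero normalizing constant.

\medskip
{\it Step 2: The obstruction of $\hat\Phi$.} Contraction with $e$ gives exact sequences on $\cN$:
\begin{equation}\label{kos}
0\to\Lambda^1_e\to W\to\mathbb C\to0,\qquad 0\to\Lambda^2_e\to\Lambda^2W\to W\to\mathbb C\to0 .
\end{equation}
They come from the Koszul resolutions of $\Omega^1$ and $\Omega^2$ on $\mathbb P(W)$. The middle terms $\cO(-1)$ and $\cO(-2)$ there have no cohomology. Hence the extension classes generate $H^p(\mathbb P(W),\Omega^p)$ for $p=1,2$. They are thus non-zero multiples of $c$ and $c^2$, where $c$ is the hyperplane class.

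Take the tensor product of $s$ copies of the second resolution and $|S|$ copies of the first. It has length $n$, and its extension class is the cup product. Its dual is a resolution of the sheaf of which $\nu$ is a section. For this resolution, $\ob\nu$ is up to sign the image of the extension class under $\nu$. This image is a non-zero multiple of $c^n\in H^n(Z,\Omega^n_Z)$, and $c^n\neq0$ since $Z$ has degree two. So $\ob\nu\ne0$.

We next map the complexes of solutions in Lemma \ref{resol} to the complexes (\ref{kos}). For the curvature, use
\[
R\mapsto R'(0),\qquad C\mapsto C(0),\qquad\omega\mapsto\omega .
\]
By (\ref{cx}) and (\ref{Rprime}), this is a chain map to the second complex tensored with $\Lambda^2W$. It is the identity on the last term.

For $i\in S$, use
\[
(u,p)\mapsto(dUu)(0),\qquad p\mapsto Up .
\]
Since $\Theta U=U(\Theta-w)$, equation (\ref{Jhat}) gives $\Theta Uu=Up$. So this is a chain map to the first complex tensored with $\cH_w$.

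For $i\notin S$, use $(u,p)\mapsto(Uu)(0)$, a chain map to $\cH_w$ placed in degree zero. On the solutions with zero tail it is again $U:\cP_w\to\cH_w$.

The map $U:\cP_w\to\cH_w$ kills $Q\cP_{w-2}$, by Schur's lemma. On $\cH_w$ it is $\prod_{\omega=1}^w(n+2\omega-2)$ times the $w$-th derivative, hence a non-zero scalar.

Now $\hat\Phi$ is the pullback of $\nu\otimes\Phi$ under the tensor product of these chain maps. In homological degree $n$, this product vanishes on every summand other than the one indexed by $S$. Since $\ob$ commutes with chain maps,
\begin{equation}\label{obhat}
\ob\hat\Phi=c'\,\Phi,\qquad c'\ne0 .
\end{equation}

\medskip
{\it Step 3: Applying $D$.} For $\varphi$ of degree $m$, formula (\ref{D}) gives the identity
\[
D_I(y^I\varphi)=(n+2m+2)(n+m)\varphi
\]
of \cite{BEGr}. Apply it with $m=-n-1,\dots,-n-d$. For a scalar flat invariant $\sI$ of degree $-n-d$ we obtain
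\[
D^{I_1}\cdots D^{I_d}(e_{I_1}\cdots e_{I_d}\sI)=c''\,\sI,\qquad c''=\prod_{j=1}^dj(n+2j-2)\neq0 .
\]
By Proposition \ref{p2}, we can choose $\sI$ with $\ob\sI=c'\Phi$. By (\ref{serre}), (\ref{obhat}) and the $A$-linearity of $\ob$, the difference $\hat\Phi-e^{\otimes d}\sI$ has zero obstruction. So it is polynomial. Hence $D^{I_1}\cdots D^{I_d}\hat\Phi_{I_1\dots I_d}-c''\sI$ is polynomial too. With (\ref{lowest}), this shows that $\ob\sI_s(L_\Phi)$ is a fixed non-zero multiple of $\Phi$. $\Box$

\section{Proof of Theorem \ref{odd}.}

One inclusion follows from Definition \ref{weyl}. For the other, let $L$ be a contraction (\ref{amb}) formed from the Ricci-flat ambient metric and the harmonic extensions. Then $L\in\mathcal I(\mathbf w;b)$ by \cite[Proposition 1]{A}, whose proof applies equally to several densities. By Proposition \ref{p1}, it suffices to show that $\sI(e,R,u)$ is polynomial.

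Given real data $(e,R,u)$, let $\tg'$ be the Ricci-flat ambient metric of the conformal structure induced by $\eta+h$. For $n$ odd, $\tg'$ exists formally, it is unique up to homogeneous diffeomorphisms fixing $\cG$, and its Taylor coefficients in normal form are polynomial in the jets of $g$ and in $g^{-1}$ \cite[Chs.~2--3]{FG}.

Both ambient spaces contain $\cG$. There is a unique isometry between their tangent spaces at $e$ which is the identity on $T_e\cG$. Use it to define normal coordinates $x'$ for $\tg'$, and put $y'=e+x'$. By Lemma \ref{normal}, $\tg'=\eta+h'$, and $\cG$ is the null cone in these coordinates.

The identity map of $\cG$ takes the form $y=\psi(y')$, where $\psi$ is homogeneous of degree one and $\psi(e)=e$. Extend $\psi$ off the cone by requiring its components to be homogeneous and $\eta$-harmonic. This determines it to infinite order, because $1+\frac n2\notin\mathbb Z$ \cite{GJMS}.

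The Taylor coefficients of $h'$ and $\psi$ depend only on $(e,R)$. The dependence is equivariant, and it is polynomial in $R$ for fixed $e$. So these coefficients are sums of tensor-valued flat invariants with $\kappa=0$. As $n$ is odd, the condition $|S|=n-2s$ cannot hold for $S=\emptyset$. By Proposition \ref{p2}, the coefficients are therefore polynomial in $(e,R)$.

It follows that $v_i=u_i\circ\psi$ is a homogeneous extension of $f_i$ whose Taylor coefficients are polynomial in $(e,R,u_i)$. Let $\Delta'$ be the Laplacian of $\tg'$. For $\varphi$ of degree $m$ we have \cite{GJMS}
\[
\Delta'(Q^j\varphi)=Q^j\Delta'\varphi+2j(n+2j+2m)Q^{j-1}\varphi .
\]
So the harmonic extension of $f_i$ is
\[
\sum_{j\ge0}a_jQ^j(\Delta')^jv_i,\qquad a_0=1,\qquad a_j=-\frac{a_{j-1}}{2j(n+2w_i-2j)} .
\]
The denominators are non-zero by hypothesis. Only finitely many terms contribute to each Taylor coefficient, so these coefficients are again polynomial in $(e,R,u_i)$. The contraction defining $L$ is a polynomial in them and in the coefficients of $h'$. Hence $\sI$ is polynomial. $\Box$

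\section{Appendix: Proofs of Lemmas \ref{normal} and \ref{curv}.}

{\it Proof of Lemma \ref{normal}:} We use the linearized jet isomorphism of Riemannian geometry; see \cite{E} and \cite[Ch.~8]{FG}. It states that $\Riem$ is a bijection from the symmetric series $h$ with $hx=0$ onto the series $R$ satisfying both Bianchi identities. The inverse is (\ref{hR}).

(i) Let $\gamma(t)=\exp_p(tx)$. Since $\tn T=\mathrm{Id}$, the field $J=T-t\dot\gamma$ is parallel along $\gamma$, with $J(0)=e$. Since $\tilde RT=0$, the field $tJ$ is a Jacobi field. Hence
\[
d(\exp_p)_x(e+x)=J(1)+\dot\gamma(1)=T,
\]
that is, $T=\Theta$. The homogeneity of $\tg$ now reads $\Theta h=0$. The Gauss lemma gives $hx=0$, and applying $\Theta$ to this gives $hy=0$. By (\ref{Ry}), $R$ solves (\ref{K}).

(ii) Equations (\ref{K}) read
\[
(e\cdot\partial)R^{l-1}=-lR^{l-2},\qquad R^{l-1}e=-R^{l-2}x .
\]
They imply
\[
(e\cdot\partial)\bigl(R^{l-1}_{IJKL}x^Jx^L\bigr)=-(l+2)R^{l-2}_{IJKL}x^Jx^L .
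\]
For the series (\ref{hR}) this gives $(e\cdot\partial)h^{l+1}=-lh^l$, which is $\Theta h=0$. Also $hx=0$, and therefore $hy=0$.

By Borel's lemma, realize $h$ smoothly on a hyperplane through $e$ transverse to the ray of $e$. Extend it by the conditions $\Theta h=0$ and $hy=0$. Then $\tg=\eta+h$ is homogeneous of degree two, and $\tg(\Theta,\cdot)=\frac12dQ$ is closed. So $\tn\Theta=\mathrm{Id}$, and near the ray of $e$, $\tg$ is a pre-ambient metric for the conformal structure it induces. Since $hx=0$ formally, the coordinates $x$ are normal to infinite order. $\Box$

\medskip
{\it Proof of Lemma \ref{curv}:} Here $Ry=0$, so $ry=0$ and
\[
k=\frac{Qr}{n-2}-\frac{\sigma\,(Q\eta-y\otimes y)}{3(n-1)(n-2)} .
\]
Write $\equiv$ for equality after pullback to the cone. This discards multiples of $Q$ and terms in which $y$ carries a free index. We have $k\equiv0$. So $\eta+\varepsilon(h+k)$ is a pre-ambient metric for the same conformal structure as $\eta+\varepsilon h$.

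The linearized Ricci tensor of a symmetric tensor $q$ is
\[
2\Ric(q)_{JL}=-\Delta q_{JL}+\partial_J(\operatorname{div}q)_L+\partial_L(\operatorname{div}q)_J-\partial_J\partial_L\tr q .
\]
We use $\Theta r=-2r$, $\operatorname{div}r=\frac12d\sigma$ and $\partial\partial(Q\sigma)\equiv2\sigma\eta$. For $q=Qr$ we find
\[
\Delta q\equiv(2n-4)r,\qquad\operatorname{div}q=\tfrac12Q\,d\sigma,\qquad\tr q=Q\sigma ,
\]
and so $\Ric(q)\equiv-(n-2)r-\sigma\eta$. For $q=\sigma(Q\eta-y\otimes y)$ we find
\[
\Delta q\equiv(2n-6)\sigma\eta,\qquad\operatorname{div}q=Q\,d\sigma+(1-n)\sigma y,\qquad\tr q=(n+1)Q\sigma ,
\]
and so $\Ric(q)\equiv-3(n-1)\sigma\eta$. It follows that $\Ric(h+k)\equiv0$. Thus the Ricci tensor of $\eta+\varepsilon(h+k)$, pulled back to the cone, is $O(\varepsilon^2)$.

Finally we recall the relation with tractors; see \cite[Ch.~3]{FG} and \cite{CG}. Any pre-ambient metric can be put in the form $2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho$. Its connection along $\cG$ is then the tractor connection with the Schouten tensor $P$ replaced by $\frac12\partial_\rho g_\rho|_{\rho=0}$. With $\zeta=P-\frac12\partial_\rho g_\rho|_{\rho=0}$, its Ricci tensor pulls back to $(n-2)\zeta+(\tr\zeta)g$.

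In our case, therefore, $\zeta=O(\varepsilon^2)$. So the tractor curvature agrees modulo $O(\varepsilon^2)$ with the curvature of $\eta+\varepsilon(h+k)$ along the cone, which is $\varepsilon R'+O(\varepsilon^2)$. $\Box$

\begin{thebibliography}{99}

\bibitem{A} S. Alexakis, \emph{On conformally invariant differential operators}, arXiv:math/0608771.

\bibitem{BEGo} T. N. Bailey, M. G. Eastwood, A. R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. {\bf 24} (1994), 1191--1217.

\bibitem{BEGr} T. N. Bailey, M. G. Eastwood, C. R. Graham, \emph{Invariant theory for conformal and CR geometry}, Ann. of Math. (2) {\bf 139} (1994), 491--552.

\bibitem{BG} T. N. Bailey, A. R. Gover, \emph{Exceptional invariants in the parabolic invariant theory of conformal geometry}, Proc. Amer. Math. Soc. {\bf 123} (1995), 2535--2543.

\bibitem{CG} A. \v Cap, A. R. Gover, \emph{Standard tractors and the conformal ambient metric construction}, Ann. Global Anal. Geom. {\bf 24} (2003), 231--259.

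\bibitem{C} J. S. Case, \emph{Yamabe problems for formally self-adjoint, conformally covariant, polydifferential operators}, arXiv:2603.14340.

\bibitem{CC} J. S. Case, O. Cieslak, \emph{A general construction of conformally covariant tridifferential operators}, arXiv:2511.10402.

\bibitem{CLY} J. S. Case, Y.-J. Lin, W. Yuan, \emph{Curved versions of the Ovsienko--Redou operators}, arXiv:2206.02476.

\bibitem{EG} M. G. Eastwood, C. R. Graham, \emph{Invariants of conformal densities}, Duke Math. J. {\bf 63} (1991), 633--671.

\bibitem{E} D. B. A. Epstein, \emph{Natural tensors on Riemannian manifolds}, J. Differential Geom. {\bf 10} (1975), 631--645.

\bibitem{FG} C. Fefferman, C. R. Graham, \emph{The ambient metric}, Ann. of Math. Studies 178, Princeton University Press, 2012.

\bibitem{Go} A. R. Gover, \emph{Invariant theory and calculus for conformal geometries}, Adv. Math. {\bf 163} (2001), 206--257.

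\bibitem{Gr} C. R. Graham, \emph{Jet isomorphism for conformal geometry}, Arch. Math. (Brno) {\bf 43} (2007), 389--415.

\bibitem{GH} C. R. Graham, K. Hirachi, \emph{Inhomogeneous ambient metrics}, arXiv:math/0611931.

\bibitem{GJMS} C. R. Graham, R. Jenne, L. J. Mason, G. Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. (2) {\bf 46} (1992), 557--565.

\bibitem{H} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem{W} H. Weyl, \emph{The classical groups}, Princeton University Press, 1946.

\end{thebibliography}
\end{document}
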